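# A geometric sieve for Frobenius elements: primitive points and endomorphism rings of Drinfeld modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Artin–Lang–Trotter conjecture on primitive points for every Drinfeld module of generic characteristic over a global function field, with a power-saving error term. It was previously known in rank one and for modules with complex multiplication. For Drinfeld $\mathbb F_q[t]$-modules without extra endomorphisms, we determine the limiting distribution of the position of the endomorphism ring of a reduction between the Frobenius order and the maximal order. In particular, this ring is maximal for a positive density of primes. We also count squarefree values of polynomials in the coefficients of the Frobenius polynomial. All three results come from a new geometric sieve for Frobenius elements.

## 1. Introduction

Let $A=\mathbb F_q[t]$, $F=\mathbb F_q(t)$ and $|b|=q^{\deg b}$. The letter $\ell$ denotes a monic irreducible element of $A$. Let $K\supset\mathbb F_q$ be a global function field. All Drinfeld modules over $K$ have generic characteristic.

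### 1.1. Previous results

**Primitive points.** Lang and Trotter [LT] conjectured that a point of infinite order on an elliptic curve over $\mathbb Q$ generates $E(\mathbb F_p)$ for a set of primes with a density predicted by Kummer theory. Gupta and Murty [GM] treated CM curves at split primes under GRH. To our knowledge the non-CM case is open even under GRH.

For a Drinfeld module $\phi$ and $a\in K$, the question is how often $a$ generates the finite module $\phi(\mathbb F_{\mathfrak p})$. It was answered for the Carlitz module by Hsu [Hs], in rank one by Hsu and Yu [HY], and for modules with complex multiplication by Kuo and Tweedle [KT22]. Without complex multiplication, the known results replace $a$ by a submodule of large rank [KT15].

**Endomorphism rings.** The endomorphism ring $\mathcal E_{\mathfrak p}$ of the reduction of $\phi$ over $\mathbb F_{\mathfrak p}$ usually lies in a chain of orders
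$$A[\pi_{\mathfrak p}]\subseteq\mathcal E_{\mathfrak p}\subseteq\mathcal O_{\mathfrak p},$$
where $\pi_{\mathfrak p}$ is the Frobenius endomorphism and $\mathcal O_{\mathfrak p}$ is the maximal order of $F(\pi_{\mathfrak p})$. In rank 2 with $q$ odd, Cojocaru and Papikian found the density of primes with $A[\pi_{\mathfrak p}]=\mathcal E_{\mathfrak p}$ [CP15]. They also showed that, without complex multiplication, the first index is almost always small [CP20]. Garai and Papikian [GP] showed that both indices are unbounded.

We know of no earlier result showing that the second index is usually small, or that it equals 1 with positive density. The related problem of squarefree Frobenius discriminants of elliptic curves has been solved on average over curves by David and Jiménez Urroz [DJ].

These problems share one obstacle. For $\mathfrak p$ of degree $n$, one must exclude an event of probability about $|\ell|^{-2}$ at every $\ell$. The Chebotarev theorem, even with the Riemann hypothesis, does this only when $\deg\ell$ is a small fraction of $n$. We remove this obstacle.

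### 1.2. New results

The degree of a prime $\mathfrak p$ of $K$ is $[\mathbb F_{\mathfrak p}:\mathbb F_q]$. Let $\Pi(n)$ be the number of primes of degree $n$. We let $n$ run over the multiples of the degree of the constant field of $K$, so that $\Pi(n)\asymp q^n/n$ for large $n$.

Suppose $\tilde K/K$ is Galois, with group $G$ and finite constant field $\mathbb F_{q^c}$. Let $G_n\subset G$ be the open coset acting on $\mathbb F_{q^c}$ by $x\mapsto x^{q^n}$. Let $\nu_n$ be Haar measure restricted to $G_n$ and normalized to have mass 1. Both depend only on $n \bmod c$. The fields below have finite constant fields by Lemma 4.1. Implied constants, and exponents $\eta>0$, depend only on the fixed data.

For the first theorem, let $\mathbf A$ be the ring of functions regular away from one place in any global function field with constant field $\mathbb F_q$. Let $\phi$ be a Drinfeld $\mathbf A$-module over $K$ and let $a\in K$ be non-torsion. Let $\tilde K$ be generated by all solutions of $\phi_b(z)=a$, for $0\ne b\in\mathbf A$.

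Call $\sigma\in G$ *$b$-primitive* if $\sigma z-z$ generates the $\mathbf A$-module $\phi[b]/(\sigma-1)\phi[b]$. This does not depend on the solution $z$. Let $\Omega$ be the set of $\sigma$ that are $b$-primitive for all $b$.

**Theorem A.** *For every such $\phi$ and $a$, with no assumption on the rank or the endomorphism ring,*
$$\#\{\mathfrak p:\deg\mathfrak p=n,\ a\text{ generates }\phi(\mathbb F_{\mathfrak p})\}=\nu_n(\Omega)\,\Pi(n)+O(q^{(1-\eta)n}).$$
*There is $b_0\neq0$ such that $\nu_n(\Omega)>0$ if and only if $G_n$ contains a $b_0$-primitive element. The set of all $\mathfrak p$ for which $a$ generates $\phi(\mathbb F_{\mathfrak p})$ is either finite or of positive Dirichlet density.*

For the next two theorems, let $\phi$ be a Drinfeld $A$-module of rank $r$ over $K$ with $\operatorname{End}_{\bar K}\phi=A$. Let $\tilde K=K(\phi_{\rm tors})$, so that $G\subset \mathrm{GL}_r(\hat A)$.

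The chain of orders above exists for all but $O(q^{n/2})$ primes of degree $n$ (see §4). The *type* of $\mathfrak p$ is the isomorphism class of the pair of $A$-modules $(\mathcal E_{\mathfrak p}/A[\pi_{\mathfrak p}],\ \mathcal O_{\mathfrak p}/\mathcal E_{\mathfrak p})$.

For almost every $\gamma=(\gamma_\ell)\in G$, all the $\gamma_\ell$ have separable characteristic polynomials. Put $\mathcal E(\gamma_\ell)=F_\ell[\gamma_\ell]\cap\mathrm{Mat}_r(A_\ell)$, and let $\mathcal O(\gamma_\ell)$ be the maximal order of $F_\ell[\gamma_\ell]$. The *type* of $\gamma$ is
$$\Big(\bigoplus_\ell\mathcal E(\gamma_\ell)/A_\ell[\gamma_\ell],\ \bigoplus_\ell\mathcal O(\gamma_\ell)/\mathcal E(\gamma_\ell)\Big).$$

**Theorem B.** *Let $r\ge2$.*

1. *The type of almost every $\gamma$ is a pair of finite modules. For every set $\mathcal T$ of types, the proportion of primes of degree $n$ with type in $\mathcal T$ is $\nu_n\{\gamma:\operatorname{type}(\gamma)\in\mathcal T\}+o(1)$.*
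2. *The primes with $\mathcal E_{\mathfrak p}=\mathcal O_{\mathfrak p}$ have positive Dirichlet density.*
3. *If $r=2$ and $G_n=\mathrm{GL}_2(\hat A)$, their proportion tends to*
$$\prod_\ell\Big(1-\frac{|\ell|}{|\ell|^3-1}\Big).$$

By (1), for any function $\xi(n)\to\infty$ we have $[\mathcal O_{\mathfrak p}:A[\pi_{\mathfrak p}]]\le\xi(n)$ for almost all $\mathfrak p$ of degree $n$. So the density-one theorem of [CP20] holds for the discriminant of the Frobenius *field*, in every rank and for every $q$. By [Zy], part (3) applies to $\phi_t=t+\tau-t^{q-1}\tau^2$ over $F$ for odd $q\ge5$.

For a square matrix $y$, let $\chi(y)=(x_1,\dots,x_r)$, where $\det(X-y)=X^r+x_1X^{r-1}+\dots+x_r$. Let $\mathbf a_{\mathfrak p}\in A^r$ be the corresponding coefficient vector of the characteristic polynomial $P_{\mathfrak p}$ of $\pi_{\mathfrak p}$.

**Theorem C.** *Let $f\in A[x_1,\dots,x_r]$ be squarefree in $F[x_1,\dots,x_r]$. The number of primes of degree $n$ for which $f(\mathbf a_{\mathfrak p})$ is squarefree is*
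$$\nu_n\{\gamma:\ell^2\nmid f(\chi(\gamma_\ell))\text{ for all }\ell\}\,\Pi(n)+O(q^{(1-\eta)n}).$$

This covers the trace of Frobenius, the Euler–Poincaré characteristic $P_{\mathfrak p}(1)$ and, for $r=2$ and $q$ odd, the Frobenius discriminant.

### 1.3. Method

Frobenius at a prime of degree $n$ is the reduction of a product of $n$ twisted matrices with entries in $K[t]$. Suppose that it meets a fixed subvariety of codimension two at many values of $t$. By interpolation, the product of the last $\varepsilon n$ factors then satisfies a polynomial relation *identically in $t$*. The coefficients of this relation have height about $q^{(1-\varepsilon)n}$. We test it at a small auxiliary prime, where Chebotarev applies. The result, Theorem D below, is an analogue of Ekedahl's sieve [Ek].

The interpolation step is inspired by the gcd bound of Bugeaud, Corvaja and Zannier [BCZ] and by Sudan's list decoding [Su]. Replacing Frobenius by an automorphism of a cover goes back to Bombieri's version of Stepanov's method [Bo]. We detect square factors by differentiating in $t$, as in Poonen [Po], using Maurischat's prolongation [Ma]. The method needs the variable $t$, and we claim nothing about elliptic curves.

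## 2. Frobenius difference equations

Fix a non-constant $\theta\in K$ and a matrix $M\in\mathrm{Mat}_d(K[t])$ with $\det M\in K^\times(t-\theta)^e$. Let $\beta\ge1$ bound the degrees of its entries. A superscript $(i)$ raises coefficients to the power $q^i$ and fixes $t$. Put
$$\Phi_n=M^{(n-1)}\cdots M^{(1)}M.$$

Choose a nonempty finite set $S$ of primes of $K$. Let $O_S$ be the ring of $S$-integers and $\bar O_S$ its integral closure in $K^{\rm sep}$. We take $S$ large enough that $\theta$, $M$ and all other fixed data are integral, and that the leading coefficient of $\det M$ is a unit.

Let $\mathcal P_n$ be the set of primes $\mathfrak p\notin S$ of degree $n$ for which $\theta$ generates $\mathbb F_{\mathfrak p}$ over $\mathbb F_q$. This omits $O(q^{n/2})$ primes of degree $n$. For $\mathfrak p\in\mathcal P_n$, let $p\in A$ be the minimal polynomial of $\theta\bmod\mathfrak p$. It has degree $n$. Modulo $\mathfrak p$, every root of any $\det\Phi_j$ is a root of $p$.

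A sequence of subsets of $\mathcal P_n$ is *negligible* if their sizes are $O(q^{(1-\eta)n})$ for some $\eta>0$.

### 2.1. Sizes

The *size* $\|x\|$ of $x\in\bar O_S$ is the maximum of $0$ and the numbers $-w(x)$, where $w$ runs over the extensions of $\operatorname{ord}_v$ for $v\in S$. The size of a polynomial or matrix is the largest size of a coefficient. We have
$$\|x+y\|\le\max(\|x\|,\|y\|),\qquad \|xy\|\le\|x\|+\|y\|,\qquad \|\Phi_m\|\ll q^m.$$
Constants have size $0$. We use three standard facts.

* **(a)** A nonzero $x\in\bar O_S$ vanishes at a place above at most $O([K(x):K]\,\|x\|)$ primes outside $S$. To see this, count the zeros of its norm.
* **(b)** Consider a homogeneous linear system over $O_S$ with $u$ unknowns, fewer than $u$ equations, and coefficients of size at most $h$. By Cramer's rule it has a nonzero solution in $O_S$ of size at most $uh$.
* **(c)** An affine variety of dimension at most $j$, over any extension of $A/\ell$, has $O(|\ell|^j)$ points with coordinates in $A/\ell$. The constant depends only on the ambient dimension and the degrees of the equations.

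### 2.2. Galois representations

Let $b\in A$ be monic. Since $\theta$ is transcendental, $M$ is invertible modulo $b$. Lang's theorem gives
$$\Psi_b\in\mathrm{GL}_d(K^{\rm sep}[t]/(b))\quad\text{with}\quad\Psi_b^{(1)}=M\Psi_b .$$
Then $\Psi_b^{(j)}=\Phi_j\Psi_b$ for all $j$. The rule $\sigma\Psi_b=\Psi_b\rho_b(\sigma)$ defines a Galois representation $\rho_b$, with image $\Gamma_b\subset\mathrm{GL}_d(A/b)$.

Represent the entries of $\Psi_b$ by polynomials of degree less than $\deg b$. Their coefficients generate a field $K_b$ with $\operatorname{Gal}(K_b/K)=\Gamma_b$. Put $\tilde K=\bigcup_bK_b$ and $G=\operatorname{Gal}(\tilde K/K)$.

**Lemma 2.1.**

1. *The coefficients of $\Psi_b$ lie in $\bar O_S$, and $\|\Psi_b\|\le\|M\|$.*
2. *The genus of $K_b$ is $O(|\Gamma_b|^2)$.*
3. *Let $\mathfrak p\in\mathcal P_n$ with $p\nmid b$. Let $w$ be a place of $K^{\rm sep}$ above $\mathfrak p$, with Frobenius element $\sigma_w$. Then $\Psi_b$ is invertible modulo $w$, the prime $\mathfrak p$ is unramified in $K_b$, and*
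$$\Phi_n\Psi_b\equiv\Psi_b\,\rho_b(\sigma_w)\pmod w.\tag{2.1}$$

*Proof.* (1) At any valuation, let $h$ and $h_M$ be the largest pole orders of the coefficients of $\Psi_b$ and of $M$. Reduction modulo $b$ does not increase pole orders. Hence $qh\le h_M+h$.

(2) Build $K_b\bar{\mathbb F}_q$ from $L_0=K\bar{\mathbb F}_q$ by steps $L_i=L_{i-1}(x_i)$ of degrees $n_i\ge2$, where each $x_i$ is a coefficient of $\Psi_b$. Let $D_i=[L_i:L_0]$. By (1), $[L_i:\bar{\mathbb F}_q(x_i)]\ll D_i$. Castelnuovo's inequality [St, Thm. 3.11.3] gives
$$\operatorname{genus}(L_i)\le n_i\operatorname{genus}(L_{i-1})+O(n_iD_i).$$
Divide by $D_i$ and sum, using $\sum n_i\le\prod n_i\le|\Gamma_b|$.

(3) Let $\lambda$ be a root of $b$, of degree $k$ over $\mathbb F_q$. Evaluating $\Psi_b^{(k)}=\Phi_k\Psi_b$ at $\lambda$ gives $(\det\Psi_b(\lambda))^{q^k-1}=\det\Phi_k(\lambda)$. This is a unit at $w$ because $p\nmid b$. So $\Psi_b$ is invertible modulo $w$, which forces $\rho_b$ to be trivial on inertia. Finally, $\sigma_w\Psi_b\equiv\Psi_b^{(n)}=\Phi_n\Psi_b$. ∎

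For a Galois extension of $K$ of degree $D$ and genus $D'$, the effective Chebotarev theorem for primes of degree $n$ has error $O((D+D')q^{n/2})$ [FJ, Prop. 6.4.8]. Suppose that $\tilde K$ has finite constant field. Let $\mathcal C\subset G$ be conjugation-stable and *defined modulo $b$*, meaning that it is the preimage of a subset of $\Gamma_b$. For $\deg b<n$ we obtain
$$\#\{\mathfrak p\in\mathcal P_n:\operatorname{Frob}_{\mathfrak p}\in\mathcal C\}=\nu_n(\mathcal C)\,\Pi(n)+O(|b|^{2d^2}q^{n/2}).\tag{2.2}$$

## 3. The geometric sieve

Call $M$ *$g$-large* if the following two conditions hold.

* The constant field of $\tilde K$ is finite.
* For all but finitely many $\ell$, the group $\Gamma_\ell$ has $\gg|\ell|^g$ elements and lies in a union of $O(1)$ affine subspaces of $\mathrm{Mat}_d(A/\ell)$ of dimension $g$.

Let $y$ denote a $d\times d$ matrix of variables.

**Theorem D.** *Let $M$ be $g$-large, with $g\ge2$, and let $f_1,\dots,f_k\in K[t,y]$. Suppose that for infinitely many $\lambda\in\bar{\mathbb F}_q$, the common zero set of the $f_i(\lambda,y)$ in $\mathrm{Mat}_d(\bar K)$ has dimension at most $g-2$. Fix $\delta>0$. Then the primes $\mathfrak p\in\mathcal P_n$ for which the polynomials*
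$$f_i(t,\Phi_n)\bmod\mathfrak p\ \in\ \mathbb F_{\mathfrak p}[t]$$
*have a common divisor that is prime to $p$ and has degree at least $\delta n$ form a negligible set.*

### 3.1. Testing a relation at an auxiliary prime

For $0<\varepsilon<1/2$, put
$$m=n-\lfloor\varepsilon n\rfloor,\qquad Y=M^{(n-1)}\cdots M^{(m)}.$$
Then $\Phi_n=Y\Phi_m$ and $\deg_tY\le\beta\varepsilon n$. For a set $I$ of matrix positions, $y_I$ denotes the corresponding variables.

**Proposition 3.1.** *Let $M$ be $g$-large, and fix $N$ and $\varepsilon$. Suppose that for every large $n$ and every set $I$ of $g$ positions we are given a nonzero $Q_I\in O_S[t,y_I]$ with*
$$\deg_tQ_I\le n,\qquad\deg_yQ_I\le N,\qquad\|Q_I\|\ll n^2q^m.$$
*Then the set $\mathcal X_n$ of $\mathfrak p\in\mathcal P_n$ such that $Q_I(t,Y)\equiv0\pmod{\mathfrak p}$ for all $I$ is negligible.*

*Proof.* Let $k=\lfloor\varepsilon n/(8d^2)\rfloor$. There are $\gg q^k$ elements $\lambda$ of degree $k$ over $\mathbb F_q$. Only $O(n)$ of them make some $Q_I(\lambda,y)$ the zero polynomial. Choose one that does not. Let $\ell$ be its minimal polynomial, and identify $A/\ell$ with $\mathbb F_q(\lambda)$.

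Put $U=\Psi_\ell(\lambda)$ and $V=\Phi_m(\lambda)U$. These are invertible matrices of sizes $O(1)$ and $O(q^m)$. For $\gamma\in\Gamma_\ell$, define
$$\xi_{I,\gamma}=(\det V)^N\,Q_I(\lambda,U\gamma V^{-1}).$$
This is an element of $\bar O_S\cap K_\ell(\lambda)$ of size $O(n^2q^m)$. Call $\gamma$ *exceptional* if $\xi_{I,\gamma}=0$ for all $I$.

Let $\Lambda$ be one of the affine subspaces covering $\Gamma_\ell$. Over $\bar K$, the set $U\Lambda V^{-1}$ is an affine subspace of dimension $g$. It therefore projects isomorphically onto some set $I$ of $g$ coordinates. For this $I$, the polynomial $\gamma\mapsto Q_I(\lambda,U\gamma V^{-1})$ is nonzero on $\Lambda$. By (c), the exceptional elements form a proportion $O(1/|\ell|)$ of $\Gamma_\ell$.

By (2.2), the primes whose entire Frobenius class in $\Gamma_\ell$ is exceptional number
$$\ll q^n/|\ell|+|\ell|^{2d^2}q^{n/2}.$$
This is negligible.

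For any other $\mathfrak p\in\mathcal X_n$, choose $w\mid\mathfrak p$ so that $\gamma=\rho_\ell(\sigma_w)$ is not exceptional. Evaluating (2.1) at $\lambda$ gives $Y(\lambda)V\equiv U\gamma\pmod w$, and $V$ is invertible modulo $w$. Thus for every $I$,
$$\xi_{I,\gamma}\equiv(\det V)^NQ_I(\lambda,Y(\lambda))\equiv0\pmod w.$$
So $\mathfrak p$ lies below a zero of one of the nonzero elements $\xi_{I,\gamma}$. By (a), the number of such primes is
$$\ll|\Gamma_\ell|\cdot k|\Gamma_\ell|\cdot n^2q^m\ll n^3q^{(1-3\varepsilon/4)n}.\qquad∎$$

### 3.2. Proof of Theorem D

We may assume $\delta\le1$. Let $J\subset K(t)[y]$ be the ideal generated by the $f_i$. All but finitely many fibres over the $t$-line have the dimension of the generic fibre. So $J$ defines a scheme of dimension at most $g-2$. Its affine Hilbert function therefore satisfies
$$\dim_{K(t)}\big(K(t)[y]_{\le N}/J_{\le N}\big)\le CN^{g-2}\qquad(N\ge1)$$
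for some constant $C$. Fix $N$ so large that
$$\frac{\delta N^g}{2\,g!}>CN^{g-2}(2+Nd\beta),\tag{3.1}$$
and put $\varepsilon=\delta/(4N\beta)$.

Choose at most $CN^{g-2}$ linear forms $L_j$ on $K(t)[y]_{\le N}$, with coefficients in $O_S[t]$, whose common kernel is $J_{\le N}$. The $O_S[t]$-module $J\cap O_S[t][y]_{\le N}$ is finitely generated. Hence some nonzero $\Delta\in O_S[t]$ multiplies it into $\sum_if_i\,O_S[t,y]$. Neither the $L_j$ nor $\Delta$ depends on $n$.

Given $I$, we seek a nonzero $Q_I\in O_S[t,y_I]$, with $\deg_tQ_I\le\delta n/2$ and $\deg_yQ_I\le N$, such that
$$Q_I^*(t,y):=(\det\Phi_m)^N\,Q_I(t,y\Phi_m^{-1})$$
lies in $J$. The number of unknown coefficients is $O(n)$ and is at least $\delta nN^g/(2\,g!)$.

The polynomial $Q_I^*$ lies in $O_S[t,y]$ and has $t$-degree at most $n+Nd\beta n$. For large $n$, the conditions $L_j(Q_I^*)=0$ thus amount to at most $CN^{g-2}(2+Nd\beta)n$ linear equations over $O_S$. Their coefficients have size $O(q^m)$. By (3.1) and (b), there is a nonzero solution with $\|Q_I\|\ll nq^m$.

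Write $\Delta Q_I^*=\sum_ih_if_i$ with $h_i\in O_S[t,y]$. Substituting $y=\Phi_n=Y\Phi_m$ gives
$$\Delta\,(\det\Phi_m)^N\,Q_I(t,Y)=\sum_ih_i(t,\Phi_n)f_i(t,\Phi_n).$$
Suppose that modulo $\mathfrak p$ the $f_i(t,\Phi_n)$ have a common divisor that is prime to $p$ and has degree at least $\delta n$. This divisor is prime to $\det\Phi_m$, so it divides $\Delta\,Q_I(t,Y)$. But
$$\deg_t\big(\Delta\,Q_I(t,Y)\big)\le O(1)+\delta n/2+N\beta\varepsilon n<\delta n,$$
and $\Delta\not\equiv0\pmod{\mathfrak p}$ for large $n$. Hence $Q_I(t,Y)\equiv0\pmod{\mathfrak p}$ for every $I$. Proposition 3.1 completes the proof. ∎

### 3.3. The prime $p$

A second interpolation handles the prime that Theorem D excludes.

**Proposition 3.2.** *Suppose that $e=1$ and that $M$ is $d^2$-large. Let $f\in A[x_1,\dots,x_d]$ be not divisible by $x_d$. Then the $\mathfrak p\in\mathcal P_n$ for which $p$ divides $f(\chi(\Phi_n))\bmod\mathfrak p$ form a negligible set.*

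*Proof.* Put $g=d^2$, and let $N_0$ be the degree in $y$ of $f(\chi(y))$. Fix $N>N_0$ such that
$$\binom{N+g}{g}-\binom{N-N_0+g}{g}<\frac14\binom{N+g}{g},$$
and put $\varepsilon=1/(8N\beta)$. For $0\le i<m$, let $\theta_i=\theta^{q^i}$ and
$$F_i(y)=f\big(\chi(y\Phi_m)\big)\big|_{t=\theta_i}.$$

Since $\theta_i$ is a simple root of $\det\Phi_m$, the matrix $\Phi_m(\theta_i)$ has rank $d-1$. So $y\Phi_m(\theta_i)$ runs over all matrices that kill a certain line. Its characteristic polynomial runs over all monic polynomials of degree $d$ with constant term $0$. As $x_d\nmid f$ and $\theta_i$ is transcendental, $F_i\ne0$.

Consider the identities
$$Q(\theta_i,y)=F_i(y)\,h_i(y)\qquad(0\le i<m),$$
where $\deg_tQ\le n/4$, $\deg_yQ\le N$ and $\deg h_i\le N-N_0$. They form a linear system in the coefficients of $Q$ and the $h_i$. By the choice of $N$, it has more unknowns than equations. There are $O(n)$ unknowns, and the coefficients have size $O(nq^m)$. By (b) there is a nonzero solution of size $O(n^2q^m)$. In this solution $Q\ne0$, because every $F_i\neq0$.

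Suppose $p$ divides $f(\chi(\Phi_n))\bmod\mathfrak p$. Then $F_i(Y(\theta_i))\equiv0$ for all $i$. So $Q(t,Y)\bmod\mathfrak p$ has the $m$ distinct roots $\theta_i\bmod\mathfrak p$. Its degree is at most $3n/8<m$, so it is zero. Apply Proposition 3.1. ∎

### 3.4. Inclusion–exclusion

Assume that $\tilde K$ has finite constant field. We have $G\subset\prod_\ell G_{(\ell)}$, where $G_{(\ell)}=\operatorname{Gal}(\bigcup_jK_{\ell^j}/K)$. For each $\ell$, let $B_\ell\subset G$ be conjugation-stable and defined modulo $\ell^2$. For each $\mathfrak p\in\mathcal P_n$, let $b_{\mathfrak p}\in A$ be either zero or monic and squarefree. Consider the following hypotheses.

* **(S1)** For $\ell\ne p$, we have $\ell\mid b_{\mathfrak p}$ if and only if $\operatorname{Frob}_{\mathfrak p}\in B_\ell$.
* **(S2)** For some $b_0\ne0$, the group $G$ contains a closed subgroup $H=\prod_{\ell\nmid b_0}H_\ell$ that has trivial components at $\ell\mid b_0$ and acts trivially on constants. The set $B_\ell$ occupies a proportion $O(|\ell|^{-2})$ of every coset of $H_\ell$ in $G_{(\ell)}$.
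* **(S3)** For every $\delta>0$, the primes with $b_{\mathfrak p}=0$ or $\deg b_{\mathfrak p}>\delta n$ are negligible.

After enlarging $b_0$, we may assume that the proportions in (S2) are at most $1/2$.

**Lemma 3.3.** *Assume (S1)–(S3).*

1. *The number of $\mathfrak p\in\mathcal P_n$ such that $b_{\mathfrak p}$ has a prime divisor of degree greater than $k$ is $O(q^{-k/2}\Pi(n)+q^{(1-\eta)n})$, uniformly in $k$.*
2. *If $\deg b_{\mathfrak p}\ll n$ whenever $b_{\mathfrak p}\neq0$, then*
$$\#\{\mathfrak p\in\mathcal P_n:b_{\mathfrak p}=1\}=\nu_n\Big(G\setminus\bigcup_\ell B_\ell\Big)\Pi(n)+O(q^{(1-\eta)n}).$$
3. *If $\mathcal U\subset G_n$ is nonempty and open, and $\mathcal UH=\mathcal U$, then $\nu_n\big(\mathcal U\setminus\bigcup_{\ell\nmid b_0}B_\ell\big)>0$.*

*Proof.* On each coset of $H$, the events $B_\ell$ for $\ell\nmid b_0$ are independent. Averaging over cosets gives (3). It also gives $\nu_n(B_b)\ll|b|^{-3/2}$ for squarefree $b$, where $B_b=\bigcap_{\ell\mid b}B_\ell$.

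Take $\delta=1/(20d^2)$. For monic squarefree $b$ with $\deg b\le\delta n$, (S1) and (2.2) give
$$\#\{\mathfrak p\in\mathcal P_n:b\mid b_{\mathfrak p}\}=\nu_n(B_b)\,\Pi(n)+O(|b|^{4d^2}q^{n/2}).$$
These error terms sum to $O(q^{3n/4})$. To get (1), sum over $b=\ell$ with $k<\deg\ell\le\delta n$, and use (S3) for larger $\ell$.

For (2), consider the sum of $\mu(b)$ over monic $b\mid b_{\mathfrak p}$ with $\deg b\le\delta n$. Outside the negligible set of (S3), it is the indicator function of $b_{\mathfrak p}=1$. On that set it is at most $q^{o(n)}$ in absolute value, by the divisor bound; when $b_{\mathfrak p}=0$ it equals $1-q$. So up to a negligible error the count is
$$\Pi(n)\sum_{\deg b\le\delta n}\mu(b)\,\nu_n(B_b).$$
The full series converges absolutely to $\nu_n(G\setminus\bigcup B_\ell)$, and its tail is $O(q^{-\delta n/2})$. ∎

## 4. The matrices attached to a Drinfeld module

Let $\phi_t=\theta+\alpha_1\tau+\dots+\alpha_r\tau^r$ define a Drinfeld $A$-module of rank $r$ over $K$, and let $a\in K$. Let $e_1,\dots,e_r$ be the standard column vectors. Let $M_\phi$ be the companion matrix with rows
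$$e_2^{\mathsf T},\ \dots,\ e_r^{\mathsf T},\quad\alpha_r^{-1}(t-\theta,-\alpha_1,\dots,-\alpha_{r-1}).$$
With $\partial=d/dt$, put
$$M_a=\begin{pmatrix}M_\phi&\alpha_r^{-1}a\,e_r\\0&1\end{pmatrix},\qquad M_{\rm jet}=\begin{pmatrix}M_\phi&\partial M_\phi\\0&M_\phi\end{pmatrix}.$$

**Lemma 4.1.** *For $M_\phi$, the representation $\rho_b$ is the action on $\phi[b]$. For $M_a$ it is $\sigma\mapsto\begin{pmatrix}\gamma&v\\0&1\end{pmatrix}$, where $\gamma$ is the action on $\phi[b]$ and $v=\sigma z-z$ for a fixed solution of $\phi_b(z)=a$. In both cases $\tilde K$ has finite constant field.*

*Proof.* Write $b(X)-b(t)=(X-t)\sum_jb_j(X)t^j$. For $z\in K^{\rm sep}$, put
$$\hat z=\sum_j\phi_{b_j}(z)\,t^j\in K^{\rm sep}[t]/(b),\qquad\mathbf s(z)=(\hat z,\hat z^{(1)},\dots,\hat z^{(r-1)})^{\mathsf T}.$$
The map $\mathbf s$ is $\mathbb F_q$-linear and Galois-equivariant. It is injective, since the coefficient of $t^{\deg b-1}$ in $\hat z$ is $z$. Letting $\phi_t$ act on coefficients, we have $(\phi_t-t)\hat z=\phi_b(z)$. Equivalently,
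$$\mathbf s(z)^{(1)}=M_\phi\,\mathbf s(z)+\alpha_r^{-1}\phi_b(z)\,e_r .$$
So $\mathbf s$ maps $\phi[b]$ in an $A$-linear way into the solutions of $\mathbf s^{(1)}=M_\phi\mathbf s$. Both modules have $|b|^r$ elements, so this map is an isomorphism.

For a basis $z_1,\dots,z_r$ of $\phi[b]$, we may therefore take $\Psi_b$ to be $\Psi^0=(\mathbf s(z_1),\dots,\mathbf s(z_r))$ for $M_\phi$. For $M_a$ we may take $\begin{pmatrix}\Psi^0&\mathbf s(z)\\0&1\end{pmatrix}$. This identifies the representations.

Let $K_\infty$ be the completion of $K$ at a pole of $\theta$. The exponential of $\phi$ is entire over $K_\infty$ and surjective on $\bar K_\infty$. Its kernel is a finitely generated lattice in $\bar K_\infty$ [Go, Ch. 4]. Choose $x\in\bar K_\infty$ with $\exp x=a$. The solutions of $\phi_b(z)=a$ are $\exp((x+\omega)/b(\theta))$ with $\omega\in\ker\exp$. So $\tilde K$ embeds in the local field $K_\infty(x,\ker\exp)$, whose residue field is finite. ∎

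We use the following standard facts for $\mathfrak p\in\mathcal P_n$; see [Ge] and [Go, §4.12].

* $P_{\mathfrak p}\in A[X]$ is the characteristic polynomial of Frobenius on $T_\ell\phi$ for $\ell\ne p$. It is a power of the minimal polynomial of $\pi_{\mathfrak p}$.
* $P_{\mathfrak p}(0)\in\mathbb F_q^\times p$, and $P_{\mathfrak p}(1)$ generates the Fitting ideal of $\phi(\mathbb F_{\mathfrak p})$.
* For $\ell\ne p$, the ring $\mathcal E_{\mathfrak p}\otimes A_\ell$ is the centralizer of Frobenius in $\operatorname{End}(T_\ell\phi)$.

In particular $P_{\mathfrak p}$ is irreducible and $\mathcal E_{\mathfrak p}$ is an order in $F(\pi_{\mathfrak p})$. Applying (2.1) to $M_\phi$ for all $\ell\neq p$ shows that
$$\chi(\Phi_n)\bmod\mathfrak p=\mathbf a_{\mathfrak p}.\tag{4.1}$$

We also use the following theorem.

**Open image theorem** ([PR]; [Pi, Thm. 1.6 and Prop. 4.3]). *Let $\phi'$ be a Drinfeld $A'$-module of generic characteristic over a global field, with $\operatorname{End}_{\bar K}\phi'=A'$ and adelic Tate module $T'$. The Galois image in $\operatorname{Aut}_{\hat A'}(T')$ is open. For a non-torsion rational point, the Galois action on its division points has open image in $T'\rtimes\operatorname{Aut}_{\hat A'}(T')$. Moreover, every $\phi$ is isogenous over a finite separable extension to the restriction of such a $\phi'$, where $A'$ is the normalization of $\operatorname{End}_{\bar K}\phi$.*

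## 5. Proof of Theorem A

Choose a non-constant $t\in\mathbf A$, and regard $\phi$ also as a Drinfeld $A$-module, of rank $r$. We use $M=M_a$, so $d=r+1$. Every nonzero element of $\mathbf A$ divides a nonzero element of $A$, so the field $\tilde K$ of §2 is that of Theorem A.

The elements $\sigma z-z$ are the reductions of a single element of $T/(\sigma-1)T$, where $T$ is the adelic Tate module. By Nakayama's lemma, for $b\in A$, an element $\sigma$ is $b$-primitive if and only if it is $\ell$-primitive for all $\ell\mid b$. Likewise $\Omega=G\setminus\bigcup B_\ell$, where $B_\ell$ is the set of elements that are not $\ell$-primitive.

Let $b_{\mathfrak p}$ be the product of the $\ell$ for which $a$ does not generate the $\mathbf A$-module $\phi(\mathbb F_{\mathfrak p})/\ell$. Then $\deg b_{\mathfrak p}\le n$, and $a$ generates $\phi(\mathbb F_{\mathfrak p})$ exactly when $b_{\mathfrak p}=1$. We verify (S1)–(S3).

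**Step 1: (S1).** Suppose $\mathfrak p\notin S$ and $\ell(\theta)$ is a unit at $\mathfrak p$. Apply the snake lemma to $\phi_\ell$ acting on
$$0\to\mathbb F_{\mathfrak p}\to\bar{\mathbb F}_{\mathfrak p}\xrightarrow{\ \pi_{\mathfrak p}-1\ }\bar{\mathbb F}_{\mathfrak p}\to0.$$
We get an $\mathbf A$-isomorphism $\phi[\ell]/(\pi_{\mathfrak p}-1)\cong\phi(\mathbb F_{\mathfrak p})/\ell$ that sends $\pi_{\mathfrak p}z-z$ to $a$. This proves (S1).

**Step 2: largeness.** The ring $R=\operatorname{End}_{\bar K}\phi$ is an order in a finite extension $E$ of $F$. Put $r'=r/[E:F]$ and $g=rr'+r$.

Apply the open image theorem over a finite extension of $K$ that contains $\mathbb F_{q^c}$. The isogeny $\phi\to\phi'$ is injective on compatible systems of $\ell$-power division points of $a$, and bijective for almost all $\ell$. So for some $b_0$, the group $G$ contains a subgroup $H$ of the shape required in (S2), with
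$$H_\ell=T_\ell\phi\rtimes\operatorname{Aut}_{R\otimes A_\ell}(T_\ell\phi),\qquad T_\ell\phi\cong(R\otimes A_\ell)^{r'}\qquad(\ell\nmid b_0).$$
The image of $H_\ell$ in $\Gamma_\ell$ has $|\ell|^r\,|\mathrm{GL}_{r'}(R/\ell)|\gg|\ell|^g$ elements.

The Galois group acts on $R$ through a finite group $\Sigma\subset\operatorname{Aut}(E/F)$. For $\sigma\in\Sigma$, let
$$L_{\sigma,\ell}=\{\gamma\in\operatorname{End}_{A/\ell}\phi[\ell]:\ \gamma u=\sigma(u)\gamma\text{ for all }u\in R\}.$$
A semilinear map is determined freely by the images of a basis. So for $\ell\nmid b_0$ this vector space has dimension $rr'$. The group $\Gamma_\ell$ lies in the union of the $g$-dimensional affine spaces $L_{\sigma,\ell}\times\mathbb A^r$ of pairs $(\gamma,v)$. Hence $M_a$ is $g$-large.

**Step 3: codimension two, and (S2).** Define the variety
$$Z_{\sigma,\ell}=\{(\gamma,v)\in L_{\sigma,\ell}\times\mathbb A^r:\operatorname{rank}(\gamma-1\mid v)<r\}.$$
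A generator over $A$ is a generator over $\mathbf A$, so $\rho_\ell(B_\ell)\subset\bigcup_\sigma Z_{\sigma,\ell}$. We claim that
$$\dim Z_{\sigma,\ell}\le g-2\quad\text{for almost all }\ell.\tag{5.1}$$
By (c), this implies (S2).

We first construct a $\sigma$-semilinear endomorphism of $R^{r'}$ that has a cyclic vector over $F$. Let $\sigma^{r'}$ have order $k$ and fixed field $E_0\subset E$. Every finite extension of $\mathbb F_q(t)$ is simple, so $E_0/F$ has finitely many intermediate fields. The norm $E\to E_0$ is a polynomial map of $F$-vector spaces. Its differential at $1$ is the trace, which is surjective. As $F$ is infinite, the norm of some nonzero $x\in E$ generates $E_0$ over $F$. After scaling we may assume $x\in R$.

The operator $\omega=x\sigma^{r'}$ on $E$ satisfies $\omega^k=N_{E/E_0}(x)$. So $F[\omega]$ contains $\sum_{i<k}E_0\,\omega^i$. This space has dimension $[E:F]$, by linear independence of automorphisms. Therefore $\omega$ has a cyclic vector $v_0$, which we may take in $R$.

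Let $\gamma$ be the $\sigma$-semilinear map on $R^{r'}$ given by $e_1\mapsto e_2\mapsto\dots\mapsto e_{r'}\mapsto xe_1$. Then $\gamma^{r'}$ acts as $\omega$ on $Ee_1$. So $v=v_0e_1$ is cyclic for $\gamma$ over $F$. Reducing modulo $\ell$, we see that the polynomial
$$\det(v,\gamma v,\dots,\gamma^{r-1}v)$$
is not identically zero on $L_{\sigma,\ell}\times\mathbb A^r$, for almost all $\ell$.

Now consider the map $\mathbb G_m\times Z_{\sigma,\ell}\to L_{\sigma,\ell}\times\mathbb A^r$ given by $(s,\gamma,v)\mapsto(s\gamma,v)$. Its fibres are finite, because $s$ is an eigenvalue of $s\gamma$. The determinant above vanishes on its image, because $v$ lies in a $\gamma$-stable hyperplane. Hence $\dim Z_{\sigma,\ell}+1\le g-1$, which is (5.1).

**Step 4: (S3) away from $p$.** The ring $K^{\rm sep}\{\tau\}$ is a free $K^{\rm sep}[t]$-module with basis $\mathbf e=(1,\tau,\dots,\tau^{r-1})^{\mathsf T}$, where $t$ acts by right multiplication by $\phi_t$. For $u\in R$, define $\Theta_u\in\mathrm{Mat}_r(K^{\rm sep}[t])$ by $\mathbf eu=\Theta_u\mathbf e$. Applying this identity to $\hat z$, for $z\in\phi[\ell]$, gives $\mathbf s(uz)=\Theta_u\mathbf s(z)$. So $\Psi^0$ conjugates the matrix of $u$ on $\phi[\ell]$ into $\Theta_u\bmod\ell$.

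Let $Z_\sigma\subset\mathbb A^1\times\mathrm{Mat}_d$ consist of the pairs $\Big(t,\begin{pmatrix}y_0&y_1\\0&1\end{pmatrix}\Big)$ such that
$$y_0\Theta_u=\Theta_{\sigma u}\,y_0\ \text{ for all }u\in R,\qquad\operatorname{rank}(y_0-1\mid y_1)<r.$$
The union $Z=\bigcup_\sigma Z_\sigma$ is Galois-stable. It is therefore the zero set of some $f_1,\dots,f_k\in K[t,y]$. By the Nullstellensatz, after enlarging $S$, the $f_i$ also vanish on the solutions of the equations of each $Z_\sigma$ modulo any place outside $S$.

For a root $\lambda$ of $\ell$, conjugation by $\Psi_\ell(\lambda)$ carries $Z_{\sigma,\ell}$ onto the fibre of $Z_\sigma$ at $t=\lambda$. By (5.1), the $f_i$ satisfy the hypothesis of Theorem D.

The same conjugation is valid modulo $w\mid\mathfrak p$ when $\ell\ne p$. If also $\ell\mid b_{\mathfrak p}$, then (2.1) shows that $f_i(\lambda,\Phi_n(\lambda))\equiv0\pmod w$ for every root $\lambda$ of $\ell$. So the prime-to-$p$ part of $b_{\mathfrak p}$ divides every $f_i(t,\Phi_n)\bmod\mathfrak p$. By Theorem D, its degree is less than $\delta n$ outside a negligible set.

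**Step 5: (S3) at $p$.** If $p\mid b_{\mathfrak p}$, then $\phi(\mathbb F_{\mathfrak p})\cong A/p$, since both have $q^n$ elements. So $P_{\mathfrak p}(1)\in\mathbb F_q^\times P_{\mathfrak p}(0)$. Take any $\ell$ of degree $\lfloor n/(8d^2)\rfloor$. The action $\gamma$ of Frobenius on $\phi[\ell]$ then satisfies $\det(1-\gamma)=\zeta\det\gamma$ for some $\zeta\in\mathbb F_q^\times$.

Each of these equations is nontrivial on $L_{\sigma,\ell}$, because it fails at $\gamma=0$. So they hold for a proportion $O(1/|\ell|)$ of $\Gamma_\ell$. By (2.2), these primes are negligible. This proves (S3).

**Conclusion.** Lemma 3.3(2) gives the asymptotic formula. If $G_n$ contains $b_0$-primitive elements, apply Lemma 3.3(3) to the set of them to get $\nu_n(\Omega)>0$. If it contains none, then $\nu_n(\Omega)=0$. In that case Step 1 shows that $a$ generates $\phi(\mathbb F_{\mathfrak p})$ for only finitely many $\mathfrak p$ of degree congruent to $n$ modulo $c$. Since $\nu_n$ is periodic in $n$, the last assertion follows. ∎

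## 6. Proofs of Theorems B and C

Now $\operatorname{End}_{\bar K}\phi=A$. The symbols $\Phi_n$, $\Psi_b$ and $G$ refer to $M_\phi$, which is $r^2$-large by the open image theorem.

The map $y\mapsto\begin{pmatrix}y&\partial y\\0&y\end{pmatrix}$ is multiplicative and commutes with twisting. It takes $\Phi_n$ to the corresponding product for $M_{\rm jet}$. It takes $\Psi_{b^2}$ to a solution matrix for $M_{\rm jet}$ modulo $b$. Also, $h\mapsto(h,\partial h)$ is a bijection $A/\ell^2\to(A/\ell)^2$.

So $M_{\rm jet}$ has the same field $\tilde K$ as $M_\phi$. For almost all $\ell$, its image modulo $\ell$ consists of all invertible matrices $\begin{pmatrix}y&y'\\0&y\end{pmatrix}$. Thus $M_{\rm jet}$ is $2r^2$-large.

### 6.1. Conditions modulo $\ell^2$

Let $W\subset\mathbb A^{2r}_A$ be closed, with generic fibre of dimension at most $2r-2$. Say that $\mathbf x\in(A/\ell^2)^r$ is *bad at $\ell$* if $(\mathbf x,\partial\mathbf x)\bmod\ell$ lies in $W$. Put
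$$B_\ell=\{\gamma\in G:\chi(\gamma_\ell)\text{ is bad at }\ell\}.$$
Let $b_{\mathfrak p}$ be the product of the $\ell$ at which $\mathbf a_{\mathfrak p}$ is bad. If there are infinitely many such $\ell$, then $\mathbf a_{\mathfrak p}$ is bad at every $\ell$, and we put $b_{\mathfrak p}=0$.

**Lemma 6.1.** *Hypotheses (S1) and (S2) hold. Hypothesis (S3) holds if the primes with $p\mid b_{\mathfrak p}$ are negligible.*

*Proof.* (S1) is clear. Let
$$Z=\{(y,y'):(\chi(y),d\chi_y(y'))\in W\},$$
viewed inside $\mathrm{Mat}_{2r}$ as above.

A matrix with a cyclic vector is conjugate to a companion matrix, and the companion matrices form a section of $\chi$. So $(y,y')\mapsto(\chi(y),d\chi_y(y'))$ is smooth wherever $y$ has a cyclic vector. The other matrices $y$ are scalars plus matrices of rank at most $r-2$, and these have codimension at least 3. Hence almost all fibres of $Z$ over the $t$-line have dimension at most $2r^2-2$.

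By (c) and the open image theorem, (S2) holds with $H_\ell=\mathrm{GL}_r(A_\ell)$.

By (4.1), $\partial\mathbf a_{\mathfrak p}=d\chi_{\Phi_n}(\partial\Phi_n)\bmod\mathfrak p$. So every $\ell\mid b_{\mathfrak p}$ divides the values of the equations of $Z$ at $(\Phi_n,\partial\Phi_n)\bmod\mathfrak p$. Theorem D for $M_{\rm jet}$ gives the last assertion. ∎

### 6.2. Proof of Theorem C

Define $W$, in coordinates $(x,x')$, by
$$f=0,\qquad\partial f+\sum_ix_i'\,\frac{\partial f}{\partial x_i}=0,$$
where $\partial f$ is the derivative of $f$ with respect to $t$. Then $\mathbf x$ is bad at $\ell$ exactly when $\ell^2\mid f(\mathbf x)$.

We check the dimension of $W$. Let $V\subset\mathbb A^r_F$ be the common zero set of $f$, $\partial f$ and all the $\partial f/\partial x_i$. Suppose $V$ has codimension one. Then some irreducible $h\in\mathbb F_q[t,x]$ of positive degree in $x$ divides all these polynomials. Since $h^2\nmid f$, the polynomial $h$ divides all its own partial derivatives, so they vanish. This is impossible for an irreducible polynomial over a perfect field. So $V$ has codimension at least 2.

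Over a point of $\{f=0\}\setminus V$, the fibre of $W$ is empty or a hyperplane. Hence $\dim W_F\le2r-2$.

Write $f=x_r^jf_0$ with $j\le1$ and $x_r\nmid f_0$. The last coordinate of $\mathbf a_{\mathfrak p}$ is a unit times $p$. So $p^2\mid f(\mathbf a_{\mathfrak p})$ implies $p\mid f_0(\mathbf a_{\mathfrak p})$. Such primes are negligible by Proposition 3.2.

Finally, $\deg f(\mathbf a_{\mathfrak p})\ll n$ by (4.1). Lemmas 6.1 and 3.3(2) prove the theorem. ∎

### 6.3. Proof of Theorem B

To $(x,x')$ attach the polynomials $P_0=X^r+\sum x_iX^{r-i}$ and $P_1=\sum x_i'X^{r-i}$. Let $W$ be the closed set where $P_0$, $dP_0/dX$ and $P_1$ have a common root. Given the root, these three equations determine $x_{r-1}$, $x_r$ and $x_r'$ from the other coordinates. So the fibres of $W$ have dimension at most $2r-2$.

Let $P\in A_\ell[X]$ be monic of degree $r$. By the Jacobian criterion, $A_\ell[X]/(P)$ is regular if and only if the coefficient vector of $P$ is not bad at $\ell$. This has two consequences.

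* We have $\ell\mid b_{\mathfrak p}$ exactly when $A[\pi_{\mathfrak p}]$ is not maximal at $\ell$.
* If $\gamma_\ell$ has separable characteristic polynomial, then $\gamma\in B_\ell$ exactly when $A_\ell[\gamma_\ell]\ne\mathcal O(\gamma_\ell)$.

If $p\mid b_{\mathfrak p}$, then $p\mid\operatorname{disc}P_{\mathfrak p}$. The discriminant, as a polynomial in $x_1,\dots,x_r$, is not divisible by $x_r$. By Proposition 3.2 and Lemma 6.1, (S1)–(S3) hold.

**Part (1).** Since $\sum_\ell\nu_n(B_\ell)<\infty$, the Borel–Cantelli lemma shows that almost every type is a pair of finite modules.

Let $\gamma_\ell$ have separable characteristic polynomial. The map
$$\mathrm{GL}_r(A_\ell)\times F_\ell[\gamma_\ell]\to\mathrm{Mat}_r(F_\ell),\qquad(h,x)\mapsto hxh^{-1},$$
is a submersion at $(1,\gamma_\ell)$. Also, $A_\ell[x]=A_\ell[\gamma_\ell]$ for $x\in F_\ell[\gamma_\ell]$ close to $\gamma_\ell$. So the $\ell$-part of the type is locally constant on the open set, of full measure, where the characteristic polynomial is separable.

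Fix $k$, and truncate each type by keeping only its $\ell$-parts with $\deg\ell\le k$. By Lemma 3.3(1), truncation changes the type for a proportion $O(q^{-k/2})+o(1)$ of the primes of degree $n$. It changes the type of $\gamma$ on a set of measure $O(q^{-k/2})$.

For $n>k$ and $P_{\mathfrak p}$ separable, the truncated type of $\mathfrak p$ is that of $\operatorname{Frob}_{\mathfrak p}$, by the description of $\mathcal E_{\mathfrak p}\otimes A_\ell$ in §4. Local constancy and (2.2), applied with fixed moduli, prove (1) for truncated types. Now let $k\to\infty$.

**Part (2).** The Dirichlet density exists by (1) and the periodicity of $\nu_n$. It suffices to prove positivity when $c\mid n$. In that case $G_n$ is an open subgroup of $\mathrm{GL}_r(\hat A)$.

For $\ell\mid b_0$, choose $h_\ell\in\mathrm{Mat}_r(A_\ell)$ whose characteristic polynomial is irreducible modulo $\ell$. For large $j$, the group $G_n$ contains an element with $\gamma_\ell=1+\ell^jh_\ell$ for all $\ell\mid b_0$. For this element, $\mathcal E(\gamma_\ell)=A_\ell[h_\ell]$ is maximal.

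So the set of $\gamma\in G_n$ for which $\mathcal E(\gamma_\ell)$ is defined and maximal at all $\ell\mid b_0$ is nonempty. It is also open and stable under $H$. Apply Lemma 3.3(3).

**Part (3).** The components $\gamma_\ell$ are independent. Put $s=|\ell|$. Almost surely we can write $\gamma_\ell=u+\ell^jh$, with $u$ scalar and $h$ non-scalar modulo $\ell$. Then $\mathcal E(\gamma_\ell)=A_\ell[h]$.

This order can be non-maximal only if $h\bmod\ell$ has a repeated eigenvalue. In that case it is non-maximal for a proportion $1/s$ of the lifts modulo $\ell^2$. There are $s^2-1$ non-scalar matrices modulo $\ell$ with a given repeated eigenvalue.

So the case $j=0$ contributes
$$\frac{(s-1)(s^2-1)}{s\,|\mathrm{GL}_2(A/\ell)|}=\frac1{s^2}$$
to the probability of non-maximality. The case $j\ge1$ has probability $1/(s(s^2-1))$. In that case $h$ is uniformly distributed, up to adding scalars, among the matrices that are non-scalar modulo $\ell$. The total probability of non-maximality is therefore
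$$\frac1{s^2}+\frac1{s(s^2-1)}\cdot\frac{s^2-1}{s^4-s}=\frac{s}{s^3-1}.\qquad∎$$
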